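\documentclass[10pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ue}{U}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\Ind}{Ind}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}\newcommand{\T}{\mathcal T}\newcommand{\Y}{\mathcal Y}
\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}\newcommand{\ee}{\mathrm e}

\begin{document}
\title{Representations of lisse minimal W-algebras and affine zigzag algebras}
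\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\g$ be a simple Lie algebra of type $D$ or $E$, and let $\W_k$ be the simple affine W-algebra attached to its minimal nilpotent orbit at an integer level $k\ge0$. This vertex algebra is known to be lisse, that is, $C_2$-cofinite. We determine its category of modules. We classify the simple modules and show that every block is either semisimple or equivalent to the category of modules over the zigzag algebra of the affine Dynkin diagram of $\g$.

We then prove a logarithmic Kazhdan--Lusztig correspondence for $\W_k$. Apart from the levels $0$ and $1$ in type $E$, the $\W_k$-modules form a non-semisimple modular tensor category, which is braided equivalent to the subregular category built by Coulembier, Etingof and Ostrik from tilting modules of a quantum group.
\end{abstract}
\maketitle

\section{Introduction}
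Let $\g$ be a complex simple Lie algebra of type $D_n$ $(n\ge4)$ or $E_n$, with Dynkin diagram $\Gamma$, and let $f\in\g$ be a minimal nilpotent element. The pair $(\g,f)$ gives rise to a finite W-algebra $\Ue(\g,f)$ and to vertex algebras $\W^k$ depending on a level $k$, see~\cite{KW}. The former is the twisted Zhu algebra of the latter~\cite{DK}. Petukhov~\cite{Pe} proved that each block of finite-dimensional $\Ue(\g,f)$-modules is either semisimple or described by the zigzag algebra $A(\Gamma)$ of Huerfano and Khovanov~\cite{HK}. As he reports, Arakawa had asked about semisimplicity because of the link with vertex algebras. Arakawa and Moreau~\cite{AM} had found that the simple quotient $\W_k$ of $\W^k$ is lisse at all integer levels from some negative bound on. The modules over a lisse vertex algebra form a finite braided monoidal category, and the basic problem is to identify it. Outside the rational case this has been done for very few algebras, the main example being the triplet algebras~\cite{CLR,GN}.

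For $\W_k$ the following is known. Rationality has been proved at some negative levels, see~\cite{Kaw,CFKLN}. At negative levels a relation with the subregular cell of the affine Weyl group appears in~\cite{BKK,Ji}. For $k\ge0$ and $\g$ of type $D_4$ or $E_n$, Arakawa, Creutzig and Kawasetsu~\cite[Conjecture~1]{ACK} conjectured that $\W_k$ is not rational. Arakawa, Creutzig, Kontrec, Linshaw and Sopin~\cite{ACKLS} have recently proved non-rationality for all $D_n$ by constructing a logarithmic module. In that type they also found generators of the maximal ideal of $\W^k$ and proposed a conjectural classification of ordinary modules.

In this article we describe the whole category of $\W_k$-modules. We classify the simple modules and prove that every non-semisimple block is given by the zigzag algebra $A(\hat\Gamma)$ of the \emph{affine} Dynkin diagram (Theorem~\ref{T1}). Petukhov's theorem is an essential input: it supplies all relations of $A(\hat\Gamma)$ away from the affine vertex. We then determine the tensor structure (Theorem~\ref{T2}). The answer is the category which Coulembier, Etingof and Ostrik~\cite{CEO} attach to a quantum group at a root of unity and the subregular nilpotent orbit. The blocks of that category were described by Ostrik and Utiralova~\cite{OU}; we do not use their description.

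Theorem~\ref{T1} has no exceptions. Theorem~\ref{T2} uses the Kazhdan--Lusztig equivalence at negative level, and for this reason we do not prove it for $k=0,1$ in type $E$.

Section~\ref{Smain} contains the statements. In Section~\ref{SW} we collect properties of $\W^k$, and in Section~\ref{Scell} we study the subregular cell. Section~\ref{Ssimple} classifies the simple modules, and Section~\ref{Sproof1} completes the proof of Theorem~\ref{T1}. In Section~\ref{Stilt} we relate tilting modules to intertwining operators, and in Section~\ref{Sproof2} we prove Theorem~\ref{T2}. A small computation with roots is placed in the Appendix.

\section{Notation and the main results}\label{Smain}
Let $r$ be the rank of $\g$, $h$ its Coxeter number, $\h$ a Cartan subalgebra and $\theta$ the highest root. Let $\hat\g=\g[t^{\pm1}]\oplus\mathbb CK\oplus\mathbb CD$ be the affine Lie algebra, with Cartan subalgebra $\hat\h$. We normalize the invariant form by $(\theta,\theta)=2$ and use it to identify $\hat\h$ with $\hat\h^*$. The simple roots are $\alpha_i$, $i\in I=\{0,\dots,r\}$, and $\delta=\alpha_0+\theta=\sum a_i\alpha_i$. We write $\Lambda_i$ for the fundamental weights, $\rho$ for their sum, $W=\langle s_i\rangle_{i\in I}$ for the affine Weyl group, and $w\cdot\lambda=w(\lambda+\rho)-\rho$.

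We view $\hat\Gamma$ as a tree with root $0$, so that we can speak of parents and children. The only child of $0$ is numbered $1$; then $a_1=2$. If $0,1,\dots,j$ are the successive vertices on the way from $0$ to $j$, we put $x_j:=s_0s_1\cdots s_j$. In particular $x_0=s_0$. We call the elements $x_j$ \emph{paths}.

The zigzag algebra of a tree with at least three vertices is the path algebra of the doubled tree modulo two kinds of relations: paths of length two between distinct vertices are zero, and all cycles of length two at a given vertex are equal. We call this cycle the \emph{loop} at the vertex. The algebra is self-injective and the loops span its socle, so every nonzero ideal contains a loop.

Throughout, $k$ is an integer with $k\ge-\max a_i$, and $\ell:=k+h$. Put
$$\Xi:=\{\lambda\in\hat\h^*\mid\lambda(K)=k,\ (\lambda,\lambda+2\rho)=0\},\qquad\lambda_i:=(\lambda+\rho,\alpha_i).$$
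Restriction identifies $\Xi$ with $\h^*$, and $\sum a_i\lambda_i=\ell$ on $\Xi$. The dominant integral weights of $\g$ correspond to
$$\Xi^+:=\{\lambda\in\Xi\mid\lambda_i\in\Z_{>0}\text{ for all }i\ne0\}.$$
Let $\Sigma$ be the set of pairs $(\mu,j)\in\Xi\times I$ such that $\mu_j\in\Z_{\ge0}$ and $\mu_i\in\Z_{>0}$ for $i\ne j$.

\begin{definition}
A weight $\lambda\in\Xi^+$ is \emph{dominant} if $\lambda_0>0$. It is \emph{subregular} if $\lambda=x_j\cdot\mu$ with $(\mu,j)\in\Sigma$. Otherwise it is \emph{deep}.
\end{definition}

Let $L(\lambda)$ be the simple $\hat\g$-module of highest weight $\lambda$, let $H$ be the functor of quantum Drinfeld--Sokolov reduction for $f$, and put $\bL(\mu,j):=H(L(x_j\cdot\mu))$. Let $\C$ be the category of finitely generated $\W_k$-modules; the operator $L_0$ is not assumed to be semisimple. Finally, $p(m)$ is the number of solutions of $\sum_{i\in I}a_in_i=m$ in nonnegative integers.

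Our first result describes $\C$ as an abelian category.

\begin{theorem}\label{T1}
a) The modules $\bL(\mu,j)$, $(\mu,j)\in\Sigma$, form a complete list of pairwise non-isomorphic simple objects of $\C$. There are $\sum_{j\in I}p(k+a_j)$ of them.

b) If $\mu_j=0$, then $\bL(\mu,j)$ is projective and injective. For each of the $p(k)$ dominant weights $\mu$, the modules $\bL(\mu,j)$, $j\in I$, are the simple objects of a block, and this block is equivalent to the category of finite-dimensional $A(\hat\Gamma)$-modules.

c) The Jordan blocks of $L_0$ on objects of $\C$ have size at most two. An indecomposable module has a block of size two if and only if it is projective and not simple.
\end{theorem}

Now let $k\ge0$ and $q=\ee^{\pi\sqrt{-1}/\ell}$. Let $\T$ be the braided category of tilting modules for Lusztig's quantum group $U_q(\g)$. Its indecomposable objects are $T(\lambda)$, $\lambda\in\Xi^+$. The direct sums of the $T(\lambda)$ with $\lambda$ deep form a thick tensor ideal, and so do the direct sums of the $T(\lambda)$ with $\lambda$ not dominant; see~\cite{Os} and~\cite[Subsection~2.3]{OU}. Let $\mathcal I$ be the largest tensor ideal of morphisms which contains the identity of $T(\lambda)$ only for deep $\lambda$. The \emph{subregular category} $\C(\g,e_{sr},\ell,q)$ is the monoidal abelian envelope of $\T/\mathcal I$, see~\cite{CEO,OU}.

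Our second result describes the tensor product $\boxtimes$ of Huang, Lepowsky and Zhang~\cite{HLZ} on $\C$.

\begin{theorem}\label{T2}
Assume that $k\ge0$ if $\g$ is of type $D$, and that $k\ge2$ if $\g$ is of type $E$. Then

a) $\C$ is rigid, and is a non-semisimple modular tensor category,

b) there is a braided tensor equivalence $\C(\g,e_{sr},\ell,q)\simeq\C$ which takes $T(x_j\cdot\mu)$ to the projective cover of $\bL(\mu,j)$ for every $(\mu,j)\in\Sigma$.
\end{theorem}

\begin{remark}
By Theorem~\ref{T1}, $\C$ is semisimple exactly when $k<0$. In particular, the non-rationality conjectured in~\cite{ACK} holds in type $E$. At $k=0$ there is a single non-semisimple block. The number of simple modules at this level is $27$ for $D_4$ and $79$ for $E_8$.
\end{remark}

\begin{remark}
Let $\Pi\subset\mathrm{SL}_2$ be the finite group with McKay graph $\hat\Gamma$. Then $A(\hat\Gamma)$ is Morita equivalent to $\bigwedge(\mathbb C^2)\rtimes\Pi$, see~\cite{HK}. For $k\ge0$ we have $\W_k=\bL(k\Lambda_0,0)$. Hence $\C$ is of tame representation type, and $\Ext^\bullet_\C(\W_k,\W_k)$ is the algebra of functions on the Kleinian singularity $\mathbb C^2/\Pi$.
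\end{remark}

\section{Properties of $\W^k$}\label{SW}
\subsection{Generators and the reduction functor}\label{SSgen}
We take $f$ to be a root vector for $-\theta$. Let $\g=\bigoplus\g_j$, $j\in\{0,\pm\frac12,\pm1\}$, be the eigenspace decomposition for $\theta/2$. The centralizer $\g^\natural$ of the $\mathfrak{sl}_2$-subalgebra of $\theta$ is semisimple. It has Cartan subalgebra $\h^\natural=\theta^\perp$ and simple roots $\alpha_2,\dots,\alpha_r$.

We recall the construction of~\cite{KW}. Let $u_a$ be a basis of root vectors of $\g_{>0}$. The ghost superalgebra $\mathcal G$ has odd generators $\varphi_a,\varphi^a$ for each $u_a\in\g_j$. Their degrees are $-1,1$ and their conformal weights are $1-j,j$. It also has even generators $\gamma_a$ of degree $0$ and weight $\frac12$ for $u_a\in\g_{1/2}$. For a smooth module $M$ of level $k$, the space $H(M)$ is the zeroth cohomology of $M\otimes\mathcal G$ with respect to the zero mode $d$ of the field
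\begin{equation}\label{Ed}
\sum(u_a+(f,u_a))\varphi^a+\sum\varphi^a\gamma_a+(\text{a cubic term in the }\varphi_a,\varphi^a).
\end{equation}
The algebra $\W^k$ is the reduction of the universal affine vertex algebra $V^k$. It is freely generated by currents $J^u$ $(u\in\g^\natural)$, fields $G^u$ $(u\in\g_{-1/2})$ of weight $\frac32$, and a conformal vector $\omega$. By the formulas of~\cite[Theorem~2.1]{KW},
\begin{itemize}
\item[$(*)$] each of $J^u-u$ and $G^u-u$ is a linear combination of derivatives and of normally ordered products of two or more fields, each of which is a ghost or a current from $\g_0$.
\end{itemize}

Let $\mathcal O$ be the part of the category $\mathcal O$ of $\hat\g$ at level $k$ on which the Casimir operator $\Omega$ is locally nilpotent. It contains the Verma modules $M(\lambda)$, $\lambda\in\Xi$, and the Weyl modules $V(\lambda)$, $\lambda\in\Xi^+$.

Put $\mathfrak t:=\alpha_0^\perp=\h^\natural\oplus\mathbb CK\oplus\mathbb C(D+\theta/2)$ and $\bar\lambda:=\lambda|_{\mathfrak t}$. We let $\mathfrak t$ act on $\W^k$-modules so that $K=k$ and $D+\theta/2=-L_0$. Weights and characters of $\W^k$-modules refer to the generalized eigenspaces of $\mathfrak t$. We order weights using the linearly independent elements $\bar\alpha_1,\dots,\bar\alpha_r$. Every weight of level $k$ equals $\bar\lambda$ for some $\lambda\in\Xi$, and the only other choice is $s_0\cdot\lambda$.

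\begin{proposition}[{\cite[Theorem~6.3]{KW}, \cite{Ar}}]\label{PH}
The functor $H$ is exact on $\mathcal O$. Moreover,

a) $H(M(\lambda))$ is the Verma module $\bM(\lambda)$ of highest weight $\bar\lambda$, generated by the class of the highest weight vector, and
$$\ch\bM(\lambda)=\ee^{\bar\lambda}\prod_{\alpha\in R}(1-\ee^{-\bar\alpha})^{-\operatorname{mult}\alpha},\qquad R:=\{\text{positive roots }\alpha\mid(\alpha,\alpha_0)\in\{0,-1\}\},$$

b) $H(L(\lambda))$ is zero if $\lambda_0\in\Z_{>0}$, and otherwise it is the simple quotient $\bL(\lambda)$ of $\bM(\lambda)$,

c) if $\ch M=\sum c_\nu\ch M(\nu)$, then $\ch H(M)=\sum c_\nu\ch\bM(\nu)$.
\end{proposition}

The Sugawara operator $L_0$ equals $-D+\Omega/2\ell$. Hence the nilpotent part of $L_0$ on $H(M)$ is $H(\Omega)/2\ell$.

Let $0\in S\subsetneq I$ and $\lambda_0\notin\Z_{>0}$. The \emph{$S$-face} of $\bL(\lambda)$ is the sum of its weight spaces with weights in $\bar\lambda+\sum_{i\in S}\Z\bar\alpha_i$. Let $L_S(\lambda)$ and $M_S(\lambda)$ be the simple module and the Verma module for the finite-dimensional Levi subalgebra defined by $S$. Write $\ch L_S(\lambda)=\sum c_\nu\ch M_S(\nu)$. These $c_\nu$ are also the coefficients of $\ch L(\lambda)$ for $\nu\in\lambda+\sum_{i\in S}\Z\alpha_i$. So the character of the $S$-face is
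\begin{equation}\label{Eface}
\Big(\sum c_\nu\ee^{\bar\nu}\Big)\prod_{\alpha\in R,\ \operatorname{supp}\alpha\subset S}(1-\ee^{-\bar\alpha})^{-1}.
\end{equation}

\subsection{Integrable modules}\label{SSint}
Let $\theta_s$ and $h_s$ be the highest roots and the Coxeter numbers of the simple ideals of $\g^\natural$. The currents $J^u$ generate an affine algebra $\hat\g^\natural$ with levels $k_s=k+(h-h_s)/2$. These are nonnegative integers, see the Appendix. Let $\widetilde\W$ be the quotient of $\W^k$ by the ideal generated by the vectors $(J^{\theta_s}_{-1})^{k_s+1}|0\rangle$, where $J^{\theta_s}$ is the current of a root vector for $\theta_s$.

A $\W^k$-module is a $\widetilde\W$-module if and only if the real root vectors of $\hat\g^\natural$ act locally nilpotently. In this case it is a direct sum of simple highest weight $\hat\g^\natural$-modules~\cite{DLM}. We call such modules \emph{integrable}. They are closed under subquotients and extensions. We will see in Section~\ref{Ssimple} that $\widetilde\W=\W_k$. Until then, $\C$ denotes the category of finitely generated integrable modules.

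The algebra $\widetilde\W$ is lisse, by the argument of~\cite{AM}. Indeed, the nilradical of $\widetilde\W/C_2(\widetilde\W)$ is a Poisson ideal which contains the $J^{\theta_s}$. Hence it contains all $J^u$ and $G^u$. It also contains $\omega$, because a suitable bracket $\{G^u,G^v\}$ equals $\ell\omega$ plus a quadratic expression in the currents.

We need a second conformal vector. Put $\eta:=\alpha_1-\theta/2\in\h^\natural$ and $\omega^R:=\omega-\partial J^\eta$. Then $L^R_{-1}=L_{-1}$ and
\begin{equation}\label{ER}
L_0^R=L_0+\eta=-(s_1s_0D+K).
\end{equation}
The eigenvalues of $\eta$ lie in $\{0,\pm1\}$ on $\g^\natural$ and in $\{\pm\frac12,\pm\frac32\}$ on $\g_{-1/2}$. So $L_0^R$ grades $\W^k$ by nonnegative integers.

There are only finitely many integrable simple highest weight $\hat\g^\natural$-modules of the given levels. On each of them the conformal weight grows at least quadratically with the $\h^\natural$-weight $\xi$. It follows that an integrable module is grading-restricted for $L_0$ if and only if it is so for $L_0^R$. For a finitely generated grading-restricted module we also get constants $c>0$ and $c'$ such that
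\begin{equation}\label{Equad}
\operatorname{Re}L_0\ge c|\xi|^2-c'
\end{equation}
on all weights. In particular $(\widetilde\W,\omega^R)$ is an $\mathbb N$-graded lisse vertex operator algebra. By~\cite{Hu1} and~\cite[Section~2]{Mc}, the objects of $\C$ are grading-restricted, $\C$ is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra, and $(\C,\boxtimes)$ is a braided monoidal category with right exact tensor product. Every simple object of $\C$ is a highest weight module.

\begin{lemma}\label{Lint}
a) If $\bL(\lambda)$ is integrable, then all its faces are finite-dimensional.

b) Suppose that, for each simple root $\beta$ of $\hat\g^\natural$, only finitely many of the $\bar\lambda-n\bar\beta$ are weights of $\bL(\lambda)$. Then $\bL(\lambda)$ is integrable.

c) The category $\C$ has an exact duality which fixes every simple object.
\end{lemma}
\begin{proof}
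Part a). A combination of $\alpha_1,\dots,\alpha_r$ vanishes on $\h^\natural$ only if it is proportional to $\theta$, and the support of $\theta$ is $I\setminus\{0\}$. So on a face $L_0$ is an affine function of $\xi$. Now apply~(\ref{Equad}).

Part b). The highest weight vector generates an integrable $\hat\g^\natural$-module, so it is killed by the fields $J^{\theta_s}(z)^{k_s+1}$. By locality, a field which kills a vector kills the submodule generated by that vector.

Part c). Compose the Chevalley involution with a suitable element of the $\mathrm{SL}_2$-subgroup of $\theta$. We obtain an automorphism of $\g$ which fixes the $\mathfrak{sl}_2$-subalgebra of $\theta$ pointwise and acts by $-1$ on $\h^\natural$. It acts on $\W^k$. The contragredient module, twisted by this automorphism, has the same character as the original one.
\end{proof}

\subsection{The connection with $\Ue(\g,f)$}
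Spectral flow by $\eta$, see~\cite{Li}, identifies $\W^k$-modules with Ramond twisted modules. It replaces $L_0$ by $L_0^R$, up to a constant. The Ramond twisted Zhu algebra of $\W^k$ is $\Ue(\g,f)$, see~\cite{DK}. So the Zhu algebra of $(\widetilde\W,\omega^R)$ is a quotient of $\Ue(\g,f)$. We use Petukhov's theorem in the following form.

\begin{theorem}[{\cite[Theorem~2.1, Proposition~2.2, Remark~2.5]{Pe}}]\label{TPe}
Each block of finite-dimensional $\Ue(\g,f)$-modules is equivalent to the category of finite-dimensional modules over $\mathbb C$ or over $A(\Gamma)$.
\end{theorem}

\begin{proposition}\label{PZhu}
a) Simple objects of $\C$ have no self-extensions.

b) Let $\mathcal B$ be a sum of blocks of $\C$, with basic algebra $B$. Suppose that the eigenvalues of $L_0^R$ on $\mathcal B$ are real, and let $a$ be the least of them. Let $e\in B$ be the sum of the primitive idempotents of the simple modules in which $a$ occurs. Then $eBe$ is a quotient of a finite product of copies of $\mathbb C$ and $A(\Gamma)$.
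\end{proposition}
\begin{proof}
Part a). The lowest generalized $L_0^R$-eigenspace of a self-extension is a self-extension of a simple $\Ue(\g,f)$-module. It splits by Theorem~\ref{TPe}. The image of a splitting generates a complement to the given submodule.

Part b). Write $M_{[a]}$ for the generalized $a$-eigenspace. Let $\mathcal E$ be the Serre subcategory of modules over the Zhu algebra generated by the $M_{[a]}$, $M\in\mathcal B$. For $E\in\mathcal E$ let $\Ind E$ be the universal $\widetilde\W$-module generated by the lowest space $E$. Its simple quotients are determined by their lowest spaces, so they lie in $\mathcal B$. Hence $\Ind E\in\mathcal B$.

Thus the exact functor $M\mapsto M_{[a]}$ from $\mathcal B$ to $\mathcal E$ has a left adjoint with $(\Ind E)_{[a]}=E$. It is therefore a quotient functor, and $\mathcal E\simeq eBe\text{-mod}$. On the other hand, $\mathcal E$ is a full subcategory of a finite sum of blocks of $\Ue(\g,f)$-modules, closed under subquotients and direct sums. Now apply Theorem~\ref{TPe}.
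\end{proof}

\section{On the subregular cell}\label{Scell}
\subsection{Paths and forks}
Let $W^0$ be the set of elements of $W$ with no left descent other than $s_0$. Each $\lambda\in\Xi^+$ can be written uniquely as $x\cdot\mu$, where all $\mu_i\ge0$ and $x$ is longest in its coset modulo the stabilizer of $\mu$. We put $x(\lambda):=x$. For a positive real root $\alpha$ we have $x^{-1}\alpha<0$ if and only if $(\lambda+\rho,\alpha)\le0$. Hence $x(\lambda)\in W^0$.

The only right descent of $x_j$ is $s_j$. So $\lambda$ is subregular exactly when $x(\lambda)$ is a path, and subregular weights are in bijection with $\Sigma$. The paths are the elements of $W^0\setminus\{1\}$ with a unique reduced expression.

A \emph{fork} is a subset $S\subset I$ consisting of the vertices on the way from $0$ to some vertex $b$, together with two children of $b$. It is a diagram of type $D_m$ with $m\ge4$. We use standard coordinates $\epsilon_1,\dots,\epsilon_m$ for it, with $\alpha_0=\epsilon_1-\epsilon_2$. Its highest root is $\beta_S=\epsilon_1+\epsilon_2$. For $x\in W$ we let $x_S$ be the longest prefix of $x$ lying in $\langle s_i\rangle_{i\in S}$.

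\begin{lemma}\label{Lfork}
An element $x\in W^0\setminus\{1\}$ is a path if and only if $x_S$ is a path for every fork $S$.
\end{lemma}
\begin{proof}
Nontrivial prefixes of paths are paths, which gives one implication. Suppose that $x$ is not a path. Then it has a prefix $x_js_c>x_j$ which is not a path. This prefix lies in $W^0$.

If $c$ were a vertex of $x_j$, followed there by $c'$, then $x_js_c=s_{c'}x_j$. If $c$ were neither a vertex of $x_j$ nor adjacent to one, then $x_js_c=s_cx_j$. Both cases contradict $x_js_c\in W^0$. Hence $c$ is a child of a vertex $b\ne j$ of $x_j$, and $x_j$ passes through another child $c'$ of $b$. Then $x_bs_{c'}s_c=x_bs_cs_{c'}$ is a prefix of $x$. It is therefore a prefix of $x_S$ for the fork $S$ given by $b,c,c'$, and $x_S$ is not a path.
\end{proof}

Recall that the elements other than $1$ with a unique reduced expression form a two-sided cell~\cite[Section~3]{Lu}. In a finite Weyl group of type $D_m$ this cell corresponds to the minimal nilpotent orbit, of dimension $4m-6$; see~\cite[Subsection~4.3]{Jo} and~\cite[Section~5]{Pe}. The Gelfand--Kirillov dimension of a simple highest weight module is half the dimension of the orbit attached to its annihilator. Together with the translation principle~\cite{BJ}, this gives the following statement.

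\begin{proposition}\label{PGK}
Let $\lambda\in\Xi^+$ be non-dominant and let $S$ be a fork of type $D_m$. Then $L_S(\lambda)$ has Gelfand--Kirillov dimension at most $2m-3$ if and only if $x(\lambda)_S$ is a path.
\end{proposition}

\subsection{Multiplicities}
Let $C_y=\sum_wP_{w,y}(1)w$ be the Kazhdan--Lusztig basis of $\Z W$, and let $c_y\colon W\to\Z$ be the dual functions. Let $\mu$ be an integral weight, of any level, with all $\mu_i\ge0$ and not all of them zero. Let $y$ be longest in its coset modulo the stabilizer of $\mu$. Kashiwara and Tanisaki~\cite{KT} proved that
\begin{equation}\label{EKT}
\ch L(y\cdot\mu)=\sum_{w\in W}c_y(w)\ch M(w\cdot\mu),\qquad[M(w\cdot\mu):L(y\cdot\mu)]=P_{w,y}(1).
\end{equation}
The letters of a path are distinct, so $P_{w,x_j}=1$ for all $w\le x_j$.

\begin{lemma}\label{Lmult}
a) Let $(\mu,j)\in\Sigma$ and $\lambda\in\Xi^+$. Then $[V(\lambda):L(x_j\cdot\mu)]$ is $1$ if $\lambda\in\{x_j\cdot\mu,\ x_js_j\cdot\mu\}$, and $0$ otherwise.

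b) We have $c_{x_j}(ws_j)=c_{x_j}(w)+\sum_ic_{x_i}(w)+\delta_{j0}c_1(w)$, where $i$ runs over the neighbours of $j$.
\end{lemma}
\begin{proof}
Part a). We may assume that $\lambda=x\cdot\mu$ with $x\in W^0$. The multiplicity is the sum of $(-1)^{l(w)}$ over all $w\in\langle s_1,\dots,s_r\rangle$ with $wx\le x_j$. A proper subword of $x_j$ consists of an initial segment $x$, then an omitted letter, and then an arbitrary subword $w$ of the remaining letters. Here $w$ commutes with $x$. So the signs cancel unless no letters remain, that is, unless $x=x_js_j$ or $x=x_j$.

Part b). The left side plus $c_{x_j}(w)$ equals $\sum_zn_zc_z(w)$, where $n_z$ is the coefficient of $C_{x_j}$ in $C_zC_{s_j}$. If $n_z\ne0$, then $x_j\le_Rz$. So $z\in W^0$, and either $z=1$ or $z$ lies in the two-sided cell of $x_j$. Thus $z$ is $1$ or a path. For these $z$ the multiplication rule for the basis $C_z$ gives $n_{x_j}=2$. It gives $n_z=1$ if $z$ is comparable with $x_j$ and the lengths differ by one, and $n_z=0$ otherwise.
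\end{proof}

\subsection{Modules obtained by translation}
Fix a dominant $\mu\in\Xi^+$ and put $L^j:=L(x_j\cdot\mu)$. We write $M^\vee$ for the usual dual of $M\in\mathcal O$. The following modules are affine analogues of the projective objects used in~\cite[Section~7]{Pe}.

\begin{proposition}\label{PX}
There are modules $X_j\in\mathcal O$, $j\in I$, with the following properties.

a) The composition factors of $X_j$ are $L^j$ twice, $L^i$ once for each neighbour $i$ of $j$, and in addition $L(\mu)$ once if $j=0$.

b) $L^j$ is a composition factor of $\Omega X_j$.

c) The module $X_0$ contains a quotient of $V(\mu)$ with factors $L(\mu),L^0$.

d) There is a quotient $U$ of $M(x_0\cdot\mu)$ with factors $L^0,L^1$ such that $U\subset X_1$, and $U^\vee$ is both a quotient of $X_1$ and a submodule of $X_0$.
\end{proposition}
\begin{proof}
Put $\Lambda:=\mu_j\Lambda_j$ and $\nu:=\mu-\Lambda$. Then $\nu_j=0$ and $\nu_i>0$ for $i\ne j$. Let $\Theta M$ be the generalized kernel of $\Omega$ on $L(\Lambda)\otimes M$. This is an exact functor which commutes with duality.

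A weight $\xi$ of $L(\Lambda)$ satisfies $(\nu+\rho,\xi)\le(\nu+\rho,\Lambda)$. It also satisfies $(\xi,\xi)\le(\Lambda,\Lambda)$, with equality only for $\xi\in W\Lambda$, see~\cite[Proposition~11.4]{Ka}. So $\nu+\rho+\xi$ has the same norm as $\mu+\rho$ only for $\xi=\Lambda$ and $\xi=s_j\Lambda$. Hence $\Theta M(w\cdot\nu)$ has a flag with factors $M(w\cdot\mu)$ and $M(ws_j\cdot\mu)$.

Put $X_j:=\Theta L(x_j\cdot\nu)$. This module is self-dual, and a) follows from~(\ref{EKT}) and Lemma~\ref{Lmult}b). It is a quotient of $N_j:=\Theta M(x_j\cdot\nu)$, which fits into an exact sequence
$$0\to M(x_js_j\cdot\mu)\to N_j\to M(x_j\cdot\mu)\to0.$$
Since $[N_j:L^j]=2$, the kernel of $N_j\to X_j$ has no factor $L^j$.

Part b). Consider first $\Theta M(\nu)$. Its weight spaces of weights $\mu-n\alpha_j$ form the $\mathfrak{sl}_2$-module obtained by translating the singular Verma module off the wall. The Casimir operator of $\mathfrak{sl}_2$ is not semisimple on this module. So $\Omega$ induces a nonzero, hence injective, map $M(s_j\cdot\mu)\to M(\mu)$, and its kernel on $\Theta M(\nu)$ is $M(\mu)$. Now $N_j\subset\Theta M(\nu)$, while $N_j\not\subset M(\mu)$ because $[M(\mu):L^j]=1$. Hence $\Omega N_j$ is a nonzero quotient of $M(x_j\cdot\mu)$. Its factor $L^j$ survives in $X_j$.

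Parts c) and d). By a), the $X_j$ are locally finite over $\g$. So the image of $M(x_js_j\cdot\mu)$ in $X_j$ is a quotient of the corresponding Weyl module. It contains $L^j$ as a factor, and by a) and Lemma~\ref{Lmult}a) it has length two. For $j=0$ this is c). For $j=1$ we obtain $U\subset X_1$.

The quotient of $X_0$ by the submodule in c) is also a quotient of $M(x_0\cdot\mu)$ with factors $L^0,L^1$. It is isomorphic to $U$, because $[M(x_0\cdot\mu):L^1]=1$. It remains to dualize.
\end{proof}

\section{Simple integrable modules}\label{Ssimple}
\begin{proposition}\label{Psimple}
Let $\lambda\in\Xi$ and $\lambda_0\notin\Z_{>0}$. Then $\bL(\lambda)$ is integrable if and only if $\lambda$ is a subregular element of $\Xi^+$.
\end{proposition}
\begin{proof}
We first show that integrability forces $\lambda\in\Xi^+$. It gives $\lambda_i\in\Z_{>0}$ for $i\ge2$, and hence $\lambda_0+2\lambda_1\in\Z$. The $\{0,1\}$-face is finite-dimensional by Lemma~\ref{Lint}a). By~(\ref{Eface}), the Verma module $M_{\{0,1\}}(\lambda)$ of $\mathfrak{sl}_3$ is therefore reducible. So $\lambda_1$ or $\lambda_0+\lambda_1$ is a positive integer. In both cases $\lambda_0$ and $\lambda_1$ are integers. Then $\lambda_0\le0$, and hence $\lambda_1>0$.

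Now let $\lambda\in\Xi^+$, and let $S$ be a fork of type $D_m$. The root vectors for $-\epsilon_1\pm\epsilon_i$ commute. Since $\lambda_i>0$ for $i\ne0$, the module $L_S(\lambda)$ is finitely generated over the polynomial ring in these $2m-2$ variables. Hence
$$\chi:=\ch L_S(\lambda)\prod_{i=2}^m(1-\ee^{-\epsilon_1+\epsilon_i})(1-\ee^{-\epsilon_1-\epsilon_i})$$
is a finite sum, and the sum $\chi(1)$ of its coefficients is the rank of $L_S(\lambda)$ over this ring.

The roots of $R$ supported on $S$ are $\beta_S$ and the $\epsilon_i\pm\epsilon_j$ with $2\le i<j$. So by~(\ref{Eface}) the character of the $S$-face is
$$\bar\chi/(1-\ee^{-\bar\beta_S}).$$
Along each $\bar\beta_S$-string the coefficients of this series are eventually constant. These constants are nonnegative and add up to $\chi(1)$. Thus the $S$-face is finite-dimensional if and only if $\chi(1)=0$, that is, if and only if $L_S(\lambda)$ has Gelfand--Kirillov dimension less than $2m-2$. By Proposition~\ref{PGK} and Lemma~\ref{Lfork}, this holds for all forks exactly when $\lambda$ is subregular.

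By Lemma~\ref{Lint}a), integrability therefore implies that $\lambda$ is subregular. Conversely, let $\lambda$ be subregular. The simple roots of $\hat\g^\natural$ are the $\alpha_i$ with $i\ge2$ and the $\beta_S$, by Proposition~\ref{Papp}. The faces of forks are finite-dimensional, and so are the $\{0,i\}$-faces for $i\ge2$, by~(\ref{Eface}). Now apply Lemma~\ref{Lint}b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}a)]
The set $\Sigma$ has $\sum_jp(k+a_j)>0$ elements, so $\widetilde\W\ne0$. The module $\widetilde\W$ is an integrable quotient of $H(V(k\Lambda_0))$. By Lemma~\ref{Lmult}a), $V(k\Lambda_0)$ has at most one subregular composition factor. Indeed, for $k\ge0$ this factor is $L(s_0\cdot k\Lambda_0)$. For $k<0$ there are no dominant weights, so each orbit of $W$ contains at most one subregular weight. Hence $\widetilde\W$ is simple, and $\widetilde\W=\W_k$. The claim now follows from Proposition~\ref{Psimple}.
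\end{proof}

For type $D$ and $k\ge0$, the equality $\widetilde\W=\W_k$ was first proved, in a different way, in~\cite[Theorem~6.4]{ACKLS}.

\section{Proof of Theorem~\ref{T1}}\label{Sproof1}
\begin{lemma}\label{Lhw}
Let $(\mu,j)\in\Sigma$, and let $M$ be a nonzero integrable quotient of $\bM(x_j\cdot\mu)$. If $\mu_j=0$, then $M$ is simple. Otherwise $M$ is multiplicity free, and its factors other than $\bL(\mu,j)$ are among the $\bL(\mu,c)$, where $c$ is a child of $j$.
\end{lemma}
\begin{proof}
Put $\lambda=x_j\cdot\mu$ and let $i\ne0$. Neither $s_i\cdot\lambda$ nor $s_0s_i\cdot\lambda$ lies in $\Xi^+$. Indeed, their $i$-th coordinates are both $-\lambda_i$ if $i\ge2$, and they are $-\lambda_1$ and $\lambda_0$ if $i=1$. By Proposition~\ref{Psimple}, $\bM(s_i\cdot\lambda)$ has no nonzero integrable quotient.

Since $V(\lambda)$ is the cokernel of $\bigoplus_{i\ne0}M(s_i\cdot\lambda)\to M(\lambda)$, it follows that $M$ is a quotient of $H(V(\lambda))$. Now apply Lemma~\ref{Lmult}a).
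\end{proof}

\begin{lemma}\label{Lext}
The space $\Ext^1_\C(\bL(\mu,j),\bL(\mu',i))$ has dimension at most one. It is zero unless $\mu=\mu'$ is dominant and $i,j$ are adjacent.
\end{lemma}
\begin{proof}
By Proposition~\ref{PZhu}a) we may assume that the two modules are different. By Lemma~\ref{Lint}c) we may swap them, and so assume that the highest weight of $\bL(\mu,j)$ is not below that of $\bL(\mu',i)$. Given $n$ independent classes, form the corresponding extension of $\bL(\mu,j)$ by $\bL(\mu',i)^{\oplus n}$. It has simple top $\bL(\mu,j)$, whose highest weight vector lifts to a singular vector. So the extension is a highest weight module, and Lemma~\ref{Lhw} applies.
\end{proof}

This proves the first statement of Theorem~\ref{T1}b). From now on we fix a dominant $\mu$ and put $\bL^j:=\bL(\mu,j)$. The modules whose factors are among the $\bL^j$ form a direct summand $\mathcal B$ of $\C$.

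\begin{lemma}\label{Ltop}
The lowest eigenvalue of $L_0^R$ on $\bL^j$ is the same rational number $a$ for all $j\ne0$. On $\bL^0$ it is $a+\mu_0$.
\end{lemma}
\begin{proof}
The module $\bL^j$ is spanned by ordered monomials in modes of weights $-\bar\alpha$, $\alpha\in R$, applied to the highest weight vector. We put the mode of weight $-\bar\alpha_1$ on the right. By~(\ref{ER}), a mode of weight $-\bar\alpha$ changes $L_0^R$ by $(s_0s_1\alpha)(D)$. This is nonnegative for $\alpha\in R\setminus\{\alpha_1\}$, since then $s_0s_1\alpha>0$, and it is $-1$ for $\alpha=\alpha_1$. So the lowest eigenvalue is attained at the lowest weight of the $\{0,1\}$-face.

Put $\lambda=x_j\cdot\mu$. Put $\lambda'=s_1\cdot\lambda$ if $j\ne0$, and $\lambda'=s_1\cdot\mu$ if $j=0$. Formula~(\ref{Eface}) and the characters of simple $\mathfrak{sl}_3$-modules show that this face has character
$$(\ee^{\bar\lambda}-\ee^{\bar\lambda'})/(1-\ee^{-\bar\alpha_1}).$$
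(For $j=0$ the terms of $s_1s_0\cdot\mu$ and $s_0s_1s_0\cdot\mu$ cancel.) So its lowest weight is $\bar\lambda'+\bar\alpha_1$. Up to a rational constant independent of $j$, the eigenvalue of $L_0^R$ there is $-(s_0s_1(\lambda'+\rho))(D)$.

For $j\ne0$ this equals $-(\mu+\rho)(D)$, because $s_0x_j$ lies in the finite Weyl group. For $j=0$ it equals $-(\mu+\rho)(D)+\mu_0$.
\end{proof}

\subsection{Generators and relations for the block}
Identify $\mathcal B$ with $B\text{-mod}$, where $B$ is a basic algebra with primitive idempotents $e_j$, $j\in I$. By Lemma~\ref{Lext}, $B$ is generated by the $e_j$ and by elements $b_{ij}\in e_iBe_j$, one for each ordered pair of adjacent vertices. So far these elements are allowed to be zero.

The nilpotent part of $L_0$ is a natural endomorphism of every module, so it is a central element $z\in\rad B$. The modules $H(X_j)$ belong to $\mathcal B$, because integrable modules are closed under extensions. By Proposition~\ref{PX}b),
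\begin{equation}\label{Ez}
ze_jH(X_j)\ne0\quad\text{for all }j\in I.
\end{equation}

\begin{lemma}\label{Lfin}
Let $i,j\ne0$ be distinct. If they are not adjacent, then $e_iBe_j=0$. If they are adjacent, then $e_iBe_j=\mathbb Cb_{ij}$, and $e_i$ and $b_{ij}b_{ji}$ form a basis of $e_iBe_i$.
\end{lemma}
\begin{proof}
Put $e=1-e_0$. By Lemma~\ref{Ltop} and Proposition~\ref{PZhu}b), $eBe$ is a quotient of a product of copies of $\mathbb C$ and $A(\Gamma)$. Exactly $r$ vertices survive in this quotient. By~(\ref{Ez}), each of them belongs to a copy of $A(\Gamma)$ and its loop survives. Then its neighbours survive as well. So exactly one copy of $A(\Gamma)$ survives, with all its loops, and $eBe\cong A(\Gamma)$.

It remains to compare the labels. If $i,j$ are not adjacent in $\Gamma$, every path between them passes through a third vertex of $\Gamma$. Hence $e_iBe_j\subset\rad^2(eBe)$. So the tree of the zigzag algebra $eBe$ is a subgraph of $\Gamma$ with the same vertices, and it coincides with $\Gamma$. For adjacent $i,j$, every path from $j$ to $i$ involves $b_{ij}$. Thus $b_{ij}$ spans the line $e_iBe_j$.
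\end{proof}

\begin{lemma}\label{Lzero}
a) We have $e_jBe_0=0=e_0Be_j$ for $j\ge2$.

b) The module $Be_0$ has basis $e_0,\ b_{10},\ b_{01}b_{10}$, and it is isomorphic to $H(X_0)$.

c) We have $b_{10}b_{01}\ne0$.
\end{lemma}
\begin{proof}
Part a). The highest weight $\bar\mu$ of $\bL^0$ is the largest weight occurring in $\mathcal B$. The module $Be_0$ is generated by its generalized weight space of weight $\bar\mu$, so it is filtered by quotients of $\bM(x_0\cdot\mu)$. By Lemma~\ref{Lhw}, its only factors are $\bL^0$ and $\bL^1$. This is the first equality, and the second follows by duality.

Part b). Let $c$ be a child of $1$. By Lemma~\ref{Lfin}, $e_1Be_1$ is spanned by $e_1$ and $b_{1c}b_{c1}$, and by a) we have $b_{c1}b_{10}=0$. Hence
$$e_1Be_0=(e_1Be_1)b_{10}=\mathbb Cb_{10},\qquad e_0(\rad B)e_0=\mathbb Cb_{01}b_{10}.$$
By~(\ref{Ez}), $b_{01}b_{10}$ acts nontrivially on $H(X_0)$. So $Be_0$ is uniserial of length three and embeds in $H(X_0)$, which also has length three.

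Part c). We use Proposition~\ref{PX}d). The module $H(U)$ is a highest weight module with factors $\bL^0,\bL^1$, so $b_{10}$ is nonzero on it. The module $H(U^\vee)$ is the submodule of length two in $H(X_0)\cong Be_0$, so $b_{01}$ is nonzero on it.

The space $e_0H(X_1)$ is one-dimensional. The element $b_{01}$ maps onto it, because $H(U^\vee)$ is a quotient of $H(X_1)$. The element $b_{10}$ is injective on it, because $H(U)\subset H(X_1)$. Hence $b_{10}b_{01}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}b), c)]
By Lemmas~\ref{Lfin} and~\ref{Lzero}, paths of length two between distinct vertices vanish in $B$. The cycles of length two at each vertex are nonzero and proportional. Moving away from the root, we rescale $b_{jc}$ for each vertex $j$ and each child $c$ so that the cycles at $j$ become equal. This gives a surjection $A(\hat\Gamma)\to B$. It kills no loop, so it is an isomorphism.

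The central element $z$ is a linear combination of loops, and by~(\ref{Ez}) all its coefficients are nonzero. So $z^2=0$. Moreover, $z$ is nonzero on a module exactly when that module contains some $Be_j$. Since $Be_j$ is injective, it is then a direct summand. This proves c).
\end{proof}

The same argument and a comparison of lengths show that $H(X_j)\cong Be_j$ for all $j$.

\section{Tilting modules and intertwining operators}\label{Stilt}
From now on $k$ is as in Theorem~\ref{T2}. Intertwining operators are allowed to be logarithmic. Such an operator is called \emph{surjective} if its coefficients span the target.

\subsection{Passing from negative to positive level}
Let $\K_+$ be the category of $\g$-locally finite modules in $\mathcal O$. Only finitely many elements of $\Xi^+$ lie above a given one. So $L(\lambda)$ has a projective cover $P(\lambda)$ in $\K_+$, with a finite Weyl flag and $(P(\lambda):V(\nu))=[V(\nu):L(\lambda)]$; see~\cite{So}.

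Let $\K_-$ be the Kazhdan--Lusztig category of modules of finite length at level $-k-2h$. Its tensor structure is that of~\cite{HLZ}, see~\cite{Zha,Hu2}. We write $\Y_\boxtimes$ for the universal intertwining operators. By~\cite{KL}, $\K_-$ is braided equivalent to the category of finite-dimensional $U_{q^{-1}}(\g)$-modules, and Weyl modules correspond to Weyl modules. For the range of levels see~\cite[Lemma~7.1(3)]{LW}. This is the only place where we need $k\ge2$ in type $E$.

Let $\K_\pm^\Delta\subset\K_\pm$ be the subcategories of modules with a finite Weyl flag. The product $\boxtimes$ is exact on $\K_-$ and preserves $\K_-^\Delta$, with the same multiplicities as for $\g$. Passing from $q$ to $q^{-1}$ and taking duals, we obtain a monoidal anti-equivalence $T\mapsto T^\circ$ from $\T$ onto the tilting objects of $\K_-$. It takes the braiding $c_{X,Y}$ to $c^{-1}_{X^\circ,Y^\circ}$.

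\begin{definition}
Let $V$ be a vertex operator algebra, and let $F$ be a functor from $\T$ to $V$-modules with $F(\one)=V$. A \emph{multiplication} on $F$ is a natural family of intertwining operators $\Y_{X,Y}$ from $FX\otimes FY$ to $F(X\otimes Y)$ such that

1) $\Y_{\one,X}$ is the action of $V$ on $FX$,

2) $F(c_{X,Y})\Y_{X,Y}(u,z)v=\ee^{zL_{-1}}\Y_{Y,X}(v,\ee^{\pi\sqrt{-1}}z)u$,

3) for $z_1>z_2>z_1-z_2>0$, the series $\Y(u,z_1)\Y(v,z_2)w$ and $\Y(\Y(u,z_1-z_2)v,z_2)w$ converge absolutely in each conformal weight, and their sums correspond under the image of the associator.
\end{definition}

For $\mathfrak{sl}_2$, projective modules at positive level were identified with tilting modules by McRae and Yang~\cite{MY}. The use of the opposite level goes back to Finkelberg~\cite{Fi}. The underlying functor below is a form of the Arkhipov--Soergel duality, see~\cite{So,Zhu}.

\begin{proposition}\label{PPsi}
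There is a fully faithful functor $\Psi\colon\T\to\K_+$ with $\Psi T(\lambda)\cong P(\lambda)$. It carries a multiplication over $V^k$ in which all $\Y_{X,Y}$ are surjective.
\end{proposition}
\begin{proof}
Let $\mathbf G$ be the simply connected group of $\g$, and let $\D$ be its vertex algebra of chiral differential operators at level $k$. We use the following facts from~\cite{AG,Zhu}.
\begin{itemize}
\item We have $\D=\bigoplus_{n\ge0}\D_n$ and $\D_0=\mathbb C[\mathbf G]$. For $g,g'\in\D_0$ we have $Y(g,z)g'=gg'+O(z)$.
\item Left and right translations extend to commuting affine subalgebras of levels $k$ and $-k-2h$. The conformal vector is the sum of their Sugawara vectors, so $L_n=L_n^++L_n^-$.
\item For either action, $\D$ is a direct sum of copies of the regular representation of $\mathbf G[[t]]$. If $E$ is a finite-dimensional $\g$-module, then $\Hom_{\g[t]}(E,\D)$ is the Weyl module for the other action with top $\Hom_\g(E,\D_0)=E^*$.
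\end{itemize}

\emph{The functor.} For $M\in\K_\mp^\Delta$ put $\Phi M:=\Hom(M,\D)$, where homomorphisms are taken for the action of the appropriate level. By the third fact and Frobenius reciprocity, $\Phi$ is exact and takes Weyl modules to Weyl modules. So $\Phi M\in\K_\pm^\Delta$. The natural map $M\to\Phi\Phi M$ is nonzero, hence invertible, for a Weyl module with simple top. By exactness it is always invertible. Thus $\Phi$ is an exact anti-equivalence.

The module $\Phi P(\lambda)$ is indecomposable and satisfies $\Ext^1(M,\Phi P(\lambda))=0$ for all $M\in\K_-^\Delta$, so it is tilting. Comparing Weyl flags gives $\Phi P(\lambda)\cong T(\lambda)^\circ$. We put $\Psi T:=\Phi(T^\circ)$.

\emph{The operators.} Let $\D_{[a]}$ be a generalized eigenspace of $L_0^+$. Only finitely many Weyl modules of level $k$ contain the conformal weight $a$. So $\D_{[a]}$ is a smooth module of negative level whose space of $t\g[t]$-invariants is finite-dimensional. By~\cite[Part~I, Theorem~3.2]{KL}, it belongs to $\K_-$.

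Let $M,N\in\K^\Delta_-$, $\phi\in\Phi M$ and $\psi\in\Phi N$. The $a$-component of $m\otimes n\mapsto Y(\phi m,1)\psi n$ is an intertwining map at the point $1$ for the negative level. It therefore defines an element of $\Hom(M\boxtimes N,\D_{[a]})=\Phi(M\boxtimes N)_{[a]}$. By the Jacobi identity in $\D$, these elements together form an intertwining map in $\phi,\psi$ for the level $k$. Let $\Y_{M,N}$ be the corresponding intertwining operator. Conjugation by $z^{L_0}=z^{L_0^+}z^{L_0^-}$ gives
\begin{equation}\label{Efact}
Y(\phi m,z)\psi n=\big(\Y_{M,N}(\phi,z)\psi\big)\big(\Y_\boxtimes(m,z)n\big).
\end{equation}
This identity determines $\Y_{M,N}$. Naturality and condition 1) follow, and 2) follows from skew-symmetry in $\D$.

Modules with a Weyl flag are $C_1$-cofinite, so products and iterates of intertwining operators among them converge absolutely~\cite{Hu3}. Apply~(\ref{Efact}) twice to each side of the associativity identity in $\D$, and project to a joint generalized eigenspace of $L_0^\pm$. The factors of negative level on the two sides agree, by the definition of the associator in $\K_-$. Their homogeneous components span the triple tensor product. Hence the factors of level $k$ agree too, which is 3).

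\emph{Surjectivity.} By naturality and exactness, we may assume that $M$ and $N$ are Weyl modules, with tops $E$ and $E'$. Put $\mathfrak n=t^{-1}\g[t^{-1}]$. Let $\varepsilon\colon\D\to\D_0\to\mathbb C$ be evaluation at the identity. The pairing $\varepsilon(\zeta(y))$ between $\zeta\in\Phi(M\boxtimes N)$ and $y\in M\boxtimes N$ factors through the $\mathfrak n$-coinvariants of both modules.

For $\phi,\psi,m,n$ in the tops, the value of $\varepsilon$ on~(\ref{Efact}) at $z=1$ is $\varepsilon(\phi m)\varepsilon(\psi n)$. So $\Y_{M,N}(\cdot,1)$ embeds $E^*\otimes E'^*$ in the $\mathfrak n$-coinvariants of $\Phi(M\boxtimes N)$. The Weyl flag shows that these have dimension $\dim E\dim E'$. Thus the submodule spanned by the coefficients of $\Y_{M,N}$ maps onto the coinvariants, and so it is the whole module.
\end{proof}

\subsection{Reduction of intertwining operators}
Let $\Y$ be an intertwining operator among modules of $\K_+$. Its tensor product with the vertex operator of $\mathcal G$ is an intertwining operator for $V^k\otimes\mathcal G$, and the zero mode $d$ is a derivation of it. It therefore induces an intertwining operator $H(\Y)$ for $\W^k$. At irrational levels, the reduction is known to be a braided tensor functor~\cite{CDN}.

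\begin{lemma}\label{LHmult}
A multiplication on a functor $F\colon\T\to\K_+$ induces a multiplication on $H\circ F$.
\end{lemma}
\begin{proof}
Conditions 1) and 2) hold already for the complexes, since cochains of degree zero are even. For 3), fix cocycles $u,v,w$. Each of the two series is a finite sum of products of a series for $F$ and a series for $\mathcal G$. So both converge absolutely, and their sums agree.

Intertwining operators preserve $\h$-weights. Hence only finitely many $\h$-weights occur in the first tensor factor, and the terms of a given conformal weight lie in a fixed finite-dimensional space. These terms are cocycles. So the convergence and the equality pass to cohomology.
\end{proof}

\begin{proposition}\label{Pnonzero}
Let $M_1,M_2\in\K_+^\Delta$, and let $\lambda\in\Xi^+$ be non-dominant. If $\Y$ is a nonzero intertwining operator from $M_1\otimes M_2$ to $L(\lambda)$, then $H(\Y)\ne0$.
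\end{proposition}
\begin{proof}
Grade modules by the generalized eigenvalues of $L_0-\theta/2$, where $L_0$ is the Sugawara operator; we call this the energy. For $u\in\g_j$ and $n\ge1$, the operator
$$\tilde u(-n):=ut^{-n}+\delta_{n1}(f,u)$$
is homogeneous of energy $n-j\ge0$. In particular, the energies in $M_1$ and $M_2$ form discrete sets which are bounded below.

Let $Z(M)$ be the quotient of $M$ by the images of all $\tilde u(-n)$. It is graded, and it is finite-dimensional if $M$ is finitely generated. Define $\sigma\colon M\otimes\mathcal G\to Z(M)$ by taking the coefficient of the vacuum in the monomial basis of $\mathcal G$. Every term of the zero mode of~(\ref{Ed}) has, on the left, some $\tilde u(-n)$ or a creation operator of a ghost. So $\sigma d=0$, and we obtain a natural graded map $\sigma\colon H(M)\to Z(M)$.

\emph{Step 1: $\sigma$ is onto for $M\in\K_+^\Delta$.} Since $H$ is exact and $Z$ is right exact, we may assume that $M$ is a Weyl module with simple top $E$. Then $Z(M)=E$, and the image of $\sigma$ contains the highest weight vector. By property $(*)$ of Subsection~\ref{SSgen}, $\sigma$ carries $J^u_{(0)}$ and $G^u_{(0)}$ to the action of $u$. So the image is stable under $\g^\natural$ and $\g_{-1/2}$. These contain all negative simple root vectors of $\g$, so the image is $E$.

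\emph{Step 2: $Z(L(\lambda))\ne0$.} Let $u\in\g_1$ be nonzero. Since $\lambda_0\le0$, the $\mathfrak t$-weight space of $L(\lambda)$ of weight $\bar\lambda$ is free of rank one over $\mathbb C[ut^{-1}]$. All the other operators $\tilde v(-n)$, with $v$ a weight vector, strictly lower the $\mathfrak t$-weight. So the corresponding weight space of $Z(L(\lambda))$ is one-dimensional.

\emph{Step 3.} Let $\langle m_1,m_2\rangle$ be the class of $\Y(m_1,1)m_2$ in $Z(L(\lambda))$; only finitely many homogeneous components contribute. Such components span $L(\lambda)$, so this pairing is nonzero by Step~2. Choose homogeneous $m_1,m_2$ with $\langle m_1,m_2\rangle\ne0$ and with the least possible total energy $n_0$.

The commutator and iterate formulas give, for all $y_i\in M_i$,
\begin{align*}
\langle y_1,\tilde u(-n)y_2\rangle&=-\sum_{s\ge0}\tbinom{-n}s\langle ut^sy_1,y_2\rangle,\\
\langle\tilde u(-n)y_1,y_2\rangle&=-\sum_{s\ge0}(-1)^{n+s}\tbinom{-n}s\langle y_1,ut^sy_2\rangle.
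\end{align*}
The terms on the right have smaller total energy than those on the left. So in total energy $n_0$ the pairing factors through $Z(M_1)\otimes Z(M_2)$.

By Step~1, there are homogeneous cocycles $w_i$ such that $\sigma(w_i)$ is the class of $m_i$. A monomial of degree zero in $\mathcal G$ other than the vacuum has positive conformal weight. So its coefficient in $w_i$ has smaller energy than $m_i$. By the minimality of $n_0$,
$$\sigma\big(H(\Y)(w_1,1)w_2\big)=\langle m_1,m_2\rangle\ne0.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{Sproof2}
For $M\in\K_+$, let $\pi M$ be the quotient of $M$ by the images of all maps $P(\lambda)\to M$ with $\lambda$ deep. It has no deep composition factors. Only finitely many weights are not deep, so $\pi M$ has finite length and $H(\pi M)\in\C$. We define
$$F\colon\T\to\C,\qquad FT:=H(\pi\Psi T).$$

\begin{lemma}\label{LF}
a) The module $FT(\lambda)$ is zero if $\lambda$ is deep, and it is $\bL(\lambda,0)$ if $\lambda$ is dominant. If $\lambda$ is subregular, it is the projective cover of $\bL(\lambda)$.

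b) For $\lambda$ subregular and $T\in\T$, the map $\Hom(T(\lambda),T)\to\Hom(FT(\lambda),FT)$ is onto.
\end{lemma}
\begin{proof}
Part a). The deep case is clear. If $\lambda$ is dominant, then $P(\lambda)=V(\lambda)$, and we use Lemma~\ref{Lmult}a) and Proposition~\ref{PX}c).

Let $\lambda=x_j\cdot\mu$ with $(\mu,j)\in\Sigma$. If $\mu_j=0$, then $P(\lambda)=V(\lambda)$ by Lemma~\ref{Lmult}a), and $FT(\lambda)$ is simple by Lemma~\ref{Lhw}. Otherwise the Weyl factors of $P(\lambda)$ are $V(\lambda)$ and $V(x_js_j\cdot\mu)$. Let $i$ be the parent of $j$, or $i=0$ if $j=0$. Then $FT(\lambda)$ is filtered by two highest weight modules, so its simple quotients are among $\bL^j,\bL^i$. By Lemma~\ref{Lmult}a), the multiplicities of these two modules in $FT(\lambda)$ do not exceed those in $Be_j$.

By Proposition~\ref{PX}b), there is a map $g\colon P(\lambda)\to X_j$ with $\Omega g\ne0$. It induces a map $FT(\lambda)\to H(X_j)\cong Be_j$ whose image is not killed by $z$. This map is therefore onto, and it splits. The complement has no factor $\bL^j$ or $\bL^i$. So it has no simple quotient, and it is zero.

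Part b). The space $\Hom(T(\lambda),T)=\Hom(P(\lambda),\Psi T)$ maps onto $\Hom(\pi P(\lambda),\pi\Psi T)$. The functor $H$ is injective on the latter space, because the image of a nonzero map has the factor $L(\lambda)$. Both this space and $\Hom(FT(\lambda),FT)$ have dimension $[\pi\Psi T:L(\lambda)]$.
\end{proof}

In particular, $F\one=\W_k$. The kernel of $\Psi X\to\pi\Psi X$ is the sum of the images of the maps $\Psi(g)$, where $g\colon T(\lambda)\to X$ and $\lambda$ is deep. Deep tilting modules form a tensor ideal. So by naturality the operators of Proposition~\ref{PPsi} descend to the modules $\pi\Psi X$. Their reductions are quotients of the operators of Lemma~\ref{LHmult}, and hence form a multiplication on $F$.

The universal property of $\boxtimes$ now gives natural maps
$$\tau_{X,Y}\colon FX\boxtimes FY\to F(X\otimes Y).$$
The unit constraint, braiding and associator of $\C$ are defined by the formulas 1), 2), 3) for $\Y_\boxtimes$. Hence $(F,\tau)$ is a lax braided monoidal functor. The choice between $\omega$ and $\omega^R$ plays no role here: they have the same $L_{-1}$, and intertwining operators preserve $\h^\natural$-weights.

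\begin{proposition}\label{Pstrong}
All maps $\tau_{X,Y}$ are isomorphisms.
\end{proposition}
\begin{proof}
Let $T=T(\nu)$ with $\nu$ subregular. No summand of $T\otimes T^*$ has a dominant highest weight. By Lemma~\ref{LF}a), $F(T\otimes T^*)$ is projective, and every nonzero map from it to a simple module is induced by a nonzero map $g\colon\Psi(T\otimes T^*)\to L(\lambda)$ with $\lambda$ subregular. We have $g\Y_{T,T^*}\ne0$ by Proposition~\ref{PPsi}, and so $H(g\Y_{T,T^*})\ne0$ by Proposition~\ref{Pnonzero}. Hence $\tau_{T,T^*}$ is onto, and it splits.

So there is a map $\iota\colon\one\to FT\boxtimes FT^*$ with $\tau_{T,T^*}\iota=F(\mathrm{coev})$. For $X\in\T$, define $\kappa_X$ as the composition
$$F(T\otimes X)\xrightarrow{\iota\boxtimes1}FT\boxtimes FT^*\boxtimes F(T\otimes X)\xrightarrow{1\boxtimes\tau}FT\boxtimes F(T^*\otimes T\otimes X)\xrightarrow{1\boxtimes F(\mathrm{ev}\otimes1)}FT\boxtimes FX.$$
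By associativity and naturality of $\tau$,
$$\tau_{T,X}\kappa_X=F\big((1\otimes\mathrm{ev}\otimes1)(\mathrm{coev}\otimes1\otimes1)\big)=1.$$
In particular $\kappa_\one=1$. The same two properties give $\kappa_X\tau_{T,X}=\kappa_\one\boxtimes1=1$. Thus $\tau_{T,X}$ is invertible.

This conclusion extends to all direct sums $T$ of subregular and deep tilting modules, since for deep $T$ both sides vanish. These sums are closed under duals. So $FT^*$ is a dual of $FT$, and $FT\boxtimes-$ is exact.

Now take $T=T(s_0\cdot k\Lambda_0)$. Then $FT$ maps onto $\one$, so the exact functor $FT\boxtimes-$ kills no nonzero object. For arbitrary $X,Y$ we have
$$\tau_{T,X\otimes Y}(1\boxtimes\tau_{X,Y})=\tau_{T\otimes X,Y}(\tau_{T,X}\boxtimes1).$$
The three maps other than $1\boxtimes\tau_{X,Y}$ are invertible by the above. Hence $\tau_{X,Y}$ is invertible.
\end{proof}

It follows that the projective objects of $\C$ are rigid, and that they are closed under duals and tensor products. The next proof adapts a Perron--Frobenius argument of~\cite{KMMZ} and the splitting argument of~\cite{BEO}.

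\begin{proposition}\label{Prigid}
If $P\in\C$ is projective, then so is $P\boxtimes M$ for every $M\in\C$. The category $\C$ is rigid.
\end{proposition}
\begin{proof}
Let $Q=\bigoplus P_i$ be the sum of the indecomposable projective objects. The unit is simple, so the evaluation $P_i^*\boxtimes P_i\to\one$ is onto. Hence $P_j$ is a summand of $(P_j\boxtimes P_i^*)\boxtimes P_i$, and therefore of $Q\boxtimes P_i$, for all $i,j$.

We work in the real split Grothendieck ring of $\C$, which is commutative. Multiplication by $[Q]$ on the span of the $[P_i]$ has a strictly positive matrix. Let $E$ be its positive eigenvector. Then $[P]E=\operatorname{d}(P)E$ for every projective $P\ne0$, where $\operatorname{d}$ is additive and positive. We normalize $E$ by $\operatorname{d}(E)=1$, so that $E^2=E$.

Write $E[M]=y+y'$, where $y$ and $y'$ are nonnegative combinations of projective and of non-projective indecomposable objects respectively. Multiplication by $E$ gives $y+y'=\operatorname{d}(y)E+Ey'$. Applying $\operatorname{d}$ to the projective parts, we see that $Ey'$ has no projective part.

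On the other hand, $\C$ has a simple projective and injective object $S$: take $\bL(\mu,1)$ with $\mu_0=k+3$, $\mu_1=0$ and all other $\mu_i=1$. For $N\ne0$ we have
$$\Hom(S,Q\boxtimes N)=\Hom(Q^*\boxtimes S,N)\ne0,$$
because $Q^*\cong Q$ and $Q\boxtimes S$ contains every $P_j$. So $S$ is a summand of $Q\boxtimes N$. Hence $y'=0$, which proves the first claim.

Consequently, $Q\boxtimes-$ takes a short exact sequence to a split one, and this stays exact after tensoring with $M$. Since $Q\boxtimes-$ is exact and faithful, $-\boxtimes M$ is exact. If $M$ is the cokernel of a map $P'\to P$ of projective objects, then the kernel of $P^*\to P'^*$ is a dual of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Part b). By Proposition~\ref{Prigid}, $\C$ is a finite tensor category, and by Proposition~\ref{Pstrong}, $F$ is a braided monoidal functor. Its kernel is contained in $\mathcal I$ by Lemma~\ref{LF}a).

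Suppose that $g\in\mathcal I$ and $F(g)\ne0$. Take a sum $T$ of subregular tilting modules with $FT=Q$. Then $F(1_T\otimes g)$ is nonzero, and its image and cokernel are projective. So the identity of some $FT(\lambda)$, with $\lambda$ subregular, factors through it. By Lemma~\ref{LF}b), the two other maps in this factorization come from $\T$. Thus $\mathcal I$ contains a non-nilpotent, hence invertible, endomorphism of $T(\lambda)$. This contradicts the definition of $\mathcal I$. So $F$ induces a faithful functor $\T/\mathcal I\to\C$.

By~\cite[Lemma~1.1.4]{CEO}, a faithful monoidal functor $F$ to a tensor category is an abelian envelope if two conditions hold. First, every object is a quotient of some $FX$. Second, for each $b\colon FX\to FY$ there is $g\colon X'\to X$ such that $F(g)$ is onto and $bF(g)$ lies in the image of $F$. Both conditions follow from Lemma~\ref{LF}, if we take $F(g)$ to be a projective cover of $FX$.

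Part a). By~\cite[Main Theorem~1]{Mc}, the module category of a simple, self-contragredient, $\mathbb N$-graded lisse vertex operator algebra is modular as soon as it is rigid. So it remains to check that $(\W_k,\omega^R)$ is self-contragredient.

Let $\eta^\flat\in(\h^\natural)^*$ be defined by $J^\eta_1J^u=\eta^\flat(u)|0\rangle$. Passing to the contragredient module for $\omega^R$ keeps the eigenvalue of $L_0^R$ and replaces the $\h^\natural$-weight $\xi$ by $-\xi-2\eta^\flat$. This is the composition of two maps. The first is the translation by $2\eta$. It belongs to the Weyl group of $\hat\g^\natural$, because $2\eta=2\alpha_1-\theta$ lies in the root lattice of $\g^\natural$. The second is $\xi\mapsto-\xi$ with $L_0$ fixed, which is induced by the automorphism from the proof of Lemma~\ref{Lint}c). Both maps preserve the character of $\W_k$. Simple objects of $\C$ are determined by their characters, so the contragredient of $\W_k$ is isomorphic to $\W_k$.
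\end{proof}

\section{Appendix: Forks and the simple ideals of $\g^\natural$}
\begin{proposition}\label{Papp}
The map $S\mapsto\delta-\beta_S$ is a bijection from the set of forks to the set of highest roots $\theta_s$ of the simple ideals of $\g^\natural$. If $S$ has type $D_m$, the corresponding level is $k_s=k+m-2$, and it is nonnegative.
\end{proposition}
\begin{proof}
The root $\beta_S$ has coefficient $1$ at the three ends of $S$ and coefficient $2$ at its other vertices.

Case $E$. There is one fork. In Table~\ref{Tab} we list the coefficients from the vertex $0$ to the branch vertex, and then along the other two branches.
\begin{table}[h]\caption{}\label{Tab}
$\begin{array}{|c|c|c|c|c|}\hline
\g&S&\delta&\delta-\beta_S&\g^\natural\\\hline
E_6&D_5&(1,2,3;\,2,1;\,2,1)&(0,0,1;\,1,1;\,1,1)&A_5\\
E_7&D_6&(1,2,3,4;\,3,2,1;\,2)&(0,0,1,2;\,2,2,1;\,1)&D_6\\
E_8&D_8&(1,2,3,4,5,6;\,4,2;\,3)&(0,0,1,2,3,4;\,3,2;\,2)&E_7\\\hline
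\end{array}$
\end{table}

Case $D_n$. Let $c\ne0$ be an end vertex adjacent to $1$. Then $S=I\setminus\{c\}$ is a fork of type $D_n$, and $\delta-\beta_S=\alpha_c$ is the root of an ideal $A_1$. For $n=4$, the three choices of $c$ give all forks and all ideals. For $n\ge5$ there is one more fork, of type $D_4$, formed by $0$, $1$ and the two children of $1$. For it, $\delta-\beta_S$ is the highest root of the ideal $D_{n-2}$.

Comparing heights gives $h-(h_s-1)=2m-3$, so $k_s=k+m-2$. In every type the least value of $m-2$ is $\max a_i$.
\end{proof}

\end{document}
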